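\documentclass[11pt, a4paper, oneside]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks, citecolor=blue]{hyperref}
\allowdisplaybreaks
\setlist[enumerate]{leftmargin=25pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\rank}{rank}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\nrm{\lVert}{\rVert}
\DeclarePairedDelimiter\ip{\langle}{\rangle}
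\newcommand{\nrms}[1]{\Bigl\|#1\Bigr\|}

\begin{document}

\title[A non-Hilbertian space with maximal regularity]{A non-Hilbertian UMD space with the maximal regularity property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a UMD space with a Schauder basis which is not isomorphic to a Hilbert space, but on which every sectorial operator is $\mc R$-sectorial of the same angle. Thus every bounded analytic semigroup on this space has maximal $L^p$-regularity, which answers a question of Kalton and Lancien. The space is built by complex interpolation, and the proof rests on a criterion for $\mc R$-boundedness in terms of the covering numbers of orbits.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{dS64} de Simon showed that, if $-A$ generates a bounded analytic $C_0$-semigroup on a Hilbert space $X$, then $A$ has maximal $L^p$-regularity for $p\in(1,\infty)$. This means that the mild solution of $u'+Au=f$, $u(0)=0$ satisfies
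\begin{equation*}
 \nrm{u'}_{L^p(\R_+;X)}+\nrm{Au}_{L^p(\R_+;X)}\lesssim_{A,p}\nrm{f}_{L^p(\R_+;X)},\qquad f\in L^p(\R_+;X).
\end{equation*}
A Banach space on which this holds for all such $A$ is said to have the \emph{maximal regularity property}, and the problem of finding these spaces is attributed to Brezis. After counterexamples outside the class of UMD spaces had been given in \cite{CL86}, Kalton and Lancien \cite{KL00} proved that, up to isomorphism, $\ell^2$ is the only space with an unconditional basis that has this property. In particular $L^q(0,1)$ fails it for $q\in(1,\infty)\setminus\{2\}$. Explicit counterexamples were later found by Fackler \cite{Fa14,Fa16}, see also the survey \cite{Fa15}.

Such a characterization of Hilbert spaces requires a supply of semigroups. For instance, all generators on $\ell^\infty$ are bounded \cite{Lo85}, so there maximal regularity on bounded time intervals is trivial. A Schauder basis always provides many analytic semigroups with an unbounded generator, and Kalton and Lancien asked whether every space with a Schauder basis and the maximal regularity property is isomorphic to a Hilbert space (see \cite{KL00,KL02}). In \cite{KL02} they proved that a UMD space with a finite-dimensional decomposition and the maximal regularity property is isomorphic to an $\ell^2$-sum of finite-dimensional spaces. To our knowledge the question has remained open, and no non-Hilbertian UMD space with the maximal regularity property was known, with or without a basis.

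Our aim is to answer this question in the negative. To formulate the result, let $\Sigma_\sigma$ be the open sector of half-angle $\sigma$ around $\R_+$. A closed operator $A$ on $X$ is \emph{sectorial} if for some $\sigma\in(0,\pi)$ its spectrum lies in $\overline{\Sigma}_\sigma$ and the family
\begin{equation}\label{eq:resolvents}
 \bigl\{zR(z,A):z\in\CC\setminus\overline{\Sigma}_\sigma\bigr\}
\end{equation}
is bounded. It is \emph{$\mc R$-sectorial} if this family is $\mc R$-bounded for some such $\sigma$. The infima of the admissible angles are denoted by $\omega(A)$ and $\omega_{\mc R}(A)$. Here $\Gamma\subseteq\mc L(X,Y)$ is called \emph{$\mc R$-bounded} if
\begin{equation*}
 \E\nrms{\sum_{k=1}^n\eps_kT_kx_k}_Y^2\lesssim_\Gamma\E\nrms{\sum_{k=1}^n\eps_kx_k}_X^2,\qquad n\ge1,\ T_k\in\Gamma,\ x_k\in X,
\end{equation*}
with independent random signs $\eps_k$. By a theorem of Weis \cite[Theorem 4.2]{We01}, the negative generator $A$ of a bounded analytic $C_0$-semigroup on a UMD space has maximal $L^p$-regularity if and only if it is $\mc R$-sectorial with $\omega_{\mc R}(A)<\frac\pi2$. We refer to \cite{LNVW26} for recent work around this characterization.

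\begin{theorem}\label{theorem:main}
There is a Banach space $X$ with the following properties:
\begin{enumerate}[(i)]
 \item $X$ is a UMD space of type $2$ with a Schauder basis.
 \item $X$ is not isomorphic to a Hilbert space.
 \item Every sectorial operator $A$ on $X$, or on a closed subspace of $X$, is $\mc R$-sectorial with $\omega_{\mc R}(A)=\omega(A)$.
\end{enumerate}
In particular, $X$ and all of its closed subspaces have the maximal regularity property.
\end{theorem}

Theorem \ref{theorem:main} combines Theorem \ref{theorem:space} and Corollary \ref{corollary:sectorial}. Interpolation is a standard source of $\mc R$-sectoriality, see \cite{KKW06} for the complex method and the work of Lindemulder and Lorist \cite{LL22} for the real method. In these results $\mc R$-sectoriality is assumed at both endpoints, and by \cite{Fa14} sectoriality does not suffice, even if one endpoint is a Hilbert space. Our space is assembled from infinitely many interpolation spaces with a common Hilbert endpoint, with interpolation parameters that tend to zero.

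Only on spaces isomorphic to a Hilbert space is every bounded family of operators $\mc R$-bounded (see \cite[Proposition 1.13]{AB02}). We therefore have to use more about the family \eqref{eq:resolvents} than its boundedness. We call $\Gamma\subseteq\mc L(X,Y)$ \emph{thin} if there are $C,q\ge1$ such that $\nrm{T}\le C$ for all $T\in\Gamma$ and each of the orbits
\begin{equation*}
 \{Tx:T\in\Gamma\},\qquad\{T^*y^*:T\in\Gamma\},\qquad\nrm{x}_X\le1,\ \nrm{y^*}_{Y^*}\le1,
\end{equation*}
can be covered by at most $C\delta^{-q}$ balls of radius $\delta$ for all $\delta\in(0,1)$. On a superreflexive space the family \eqref{eq:resolvents} is thin as soon as it is bounded. The core of the paper is thus the following result.

\begin{theorem}\label{theorem:thinintro}
The space $X$ in Theorem \ref{theorem:main} can be chosen such that every thin family of operators from a closed subspace of $X$ to a Banach space of type $2$ is $\mc R$-bounded.
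\end{theorem}

Theorem \ref{theorem:thinintro} follows from Theorems \ref{theorem:thin} and \ref{theorem:space}. It is possible because the vectors which witness that $X$ is not Hilbertian are very numerous. They are spread over many scales, and their number exceeds any fixed power of the dimension of almost all of these scales. A thin family is too small to detect them.

Several of our tools have a long history. Spaces with subspaces of small codimension in which all subspaces of a much larger dimension are nearly Euclidean were introduced by Johnson \cite{Jo80}, who used them to decompose arbitrary subspaces. Our way of measuring closeness to a Hilbert space is taken from Pisier \cite{Pi10}, and the lemmas in Section \ref{section:defect} are variants of the arguments behind the theorems of Kwapie\'n and Maurey (see \cite[Chapter 12]{DJT95}). The thinness of resolvents adapts the estimates for basic sequences in \cite{GG71,Ja72}, and the use of the Hilbert matrix to produce conditionality is classical, see e.g. \cite{KP70}. Johnson's condition alone is not enough for our purpose, since his examples have an unconditional basis. What is different here is a decreasing sequence of almost Hilbertian norms, obtained by coupling the Hilbert matrix with large systems of almost orthogonal vectors.

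Besides Theorem \ref{theorem:main}, we will deduce that a second Hilbert space theorem holds on $X$. In Proposition \ref{proposition:real} we show that an invertible sectorial operator $A$ on $X$ has a bounded $H^\infty$-calculus if and only if $D(A^\theta)=(X,D(A))_{\theta,2}$. In this case the real and complex interpolation methods agree on the couple $(X,D(A))$.

\bigskip

The plan of the paper is the following. Section \ref{section:defect} contains two preliminary lemmas on spaces that are close to a Hilbert space. In Section \ref{section:thin} we prove an abstract criterion for the $\mc R$-boundedness of thin families, and in Section \ref{section:space} we construct a non-Hilbertian space to which it applies. The consequences for sectorial operators are collected in Section \ref{section:applications}.

\subsection*{Notation}
All Banach spaces are complex. We write $\ip{\cdot,\cdot}$ for a duality pairing and $(\cdot|\cdot)$ for an inner product. The symbol $\lesssim$ stands for an inequality up to a constant, which is absolute unless its dependence is indicated by a subscript or in the text, and $\eqsim$ stands for a two-sided inequality.

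\section{Spaces close to a Hilbert space}\label{section:defect}
We will use standard facts on interpolation from \cite{BL76} and on type, cotype, the UMD property and superreflexivity from \cite{HNVW16,HNVW17,Pi16}. Type, cotype and UMD constants are always computed with second moments.

For a scalar $m\times n$ matrix $B$ and a Banach space $Y$, let $\nrm{B}_Y$ be the norm of $B$ as an operator from $\ell^2_n(Y)$ to $\ell^2_m(Y)$. If $Y$ is a Hilbert space, this is the usual norm $\nrm{B}$. Set $\nrm{B}_{\reg}:=\sup_Y\nrm{B}_Y$. For a matrix of rank one we have $\nrm{B}_{\reg}=\nrm{B}$, so the singular value decomposition gives
\begin{equation}\label{eq:rank}
 \nrm{B}\le\nrm{B}_{\reg}\le\rank(B)\,\nrm{B}.
\end{equation}
We say that $Y$ has \emph{defect} $\theta\in[0,1]$ if
\begin{equation*}
 \nrm{B}_Y\le\nrm{B}^{1-\theta}\nrm{B}_{\reg}^\theta
\end{equation*}
for all matrices $B$. This property passes to closed subspaces and $\ell^2$-sums, and it persists when $\theta$ is increased. For an interpolation couple $(Y_0,Y_1)$ we have
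\begin{equation}\label{eq:bochner}
 [L^2(S;Y_0),L^2(S;Y_1)]_\theta=L^2(S;[Y_0,Y_1]_\theta)
\end{equation}
isometrically (see \cite[Theorem 5.1.2]{BL76}). Hence $[Y_0,Y_1]_\theta$ has defect $\theta$ whenever $Y_0$ is a Hilbert space.

Our first lemma says that, if $d^\theta$ is close to $1$, a space with defect $\theta$ behaves like a Hilbert space in dimension and in codimension $d$.

\begin{lemma}\label{lemma:splitting}
Let $Y$ be a reflexive Banach space with defect $\theta$ and let $d\ge1$.
\begin{enumerate}[(i)]
 \item\label{it:cotype} If $y_1,\dots,y_n\in Y$ span a subspace of dimension at most $d$, then
 \begin{equation*}
  \sum_{k=1}^n\nrm{y_k}^2\le d^{2\theta}\,\E\nrms{\sum_{k=1}^n\eps_ky_k}^2.
 \end{equation*}
 \item\label{it:pythagoras} If $Z\subseteq Y$ is a closed subspace of codimension at most $d$, then there is a linear projection $Q$ from $Y$ onto $Z$ with
 \begin{equation*}
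  \nrm{Qy}^2+\nrm{y-Qy}^2\le(3d)^{2\theta}\nrm{y}^2,\qquad y\in Y.
 \end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf z=(z_k)_{k=1}^n$ be vectors in some Banach space which span a subspace of dimension at most $d$. Let $P_{\mathbf z}$ be the orthogonal projection in $\ell^2_n$ onto the space of all $(\ip{z_k,z^*})_{k=1}^n$, where $z^*$ runs through the dual space. Then $\rank(P_{\mathbf z})\le d$. Testing against functionals, we see that $P_{\mathbf z}\mathbf z=\mathbf z$ and that for scalars $c_k$ and $\mathbf y\in Y^n$
\begin{equation}\label{eq:relations}
 \sum_{k=1}^nc_kz_k=0\quad\Longrightarrow\quad\sum_{k=1}^nc_k(P_{\mathbf z}\mathbf y)_k=0.
\end{equation}

For \ref{it:cotype} consider the operator $f\mapsto P_{\mathbf y}(\E\,\eps_kf)_{k=1}^n$ from $L^2(\{-1,1\}^n)$ to $\ell^2_n$. It is a contraction of rank at most $d$, so by \eqref{eq:rank} its $Y$-valued extension has norm at most $d^\theta$. This extension maps $\sum_k\eps_ky_k$ to $\mathbf y$.

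For \ref{it:pythagoras} let $\pi\colon Y\to Y/Z$ be the quotient map and let $\Lambda$ be the affine space of all linear $\ell\colon Y/Z\to Y$ for which $\pi\ell$ is the identity. The function
\begin{equation*}
 \Phi(\ell,y):=\nrm{\ell\pi y}^2+\nrm{y-\ell\pi y}^2-(3d)^{2\theta}\nrm{y}^2,\qquad\ell\in\Lambda,\ y\in Y,
\end{equation*}
is convex and continuous in $\ell$ and homogeneous of degree two in $y$. We claim that for all $y_1,\dots,y_n\in Y$ there is an $\ell\in\Lambda$ with
\begin{equation}\label{eq:average}
 \sum_{k=1}^n\Phi(\ell,y_k)\le0.
\end{equation}
Indeed, put $z_k:=\pi y_k$ and $\ell z_k:=(P_{\mathbf z}\mathbf y)_k$. By \eqref{eq:relations} this defines a linear map on the span of the $z_k$. It satisfies $\pi\ell z_k=(P_{\mathbf z}\mathbf z)_k=z_k$, so it extends to an element of $\Lambda$. The map $Ba:=(P_{\mathbf z}a,a-P_{\mathbf z}a)$ is an isometry from $\ell^2_n$ into $\ell^2_{2n}$ with $\nrm{B}_{\reg}\le2d+1\le3d$. Thus $\nrm{B}_Y\le(3d)^\theta$, which gives \eqref{eq:average}.

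Next we show that the closed convex sets
\begin{equation*}
 \Lambda(y,\eta):=\{\ell\in\Lambda:\Phi(\ell,y)\le\eta\},\qquad y\in Y,\ \eta>0,
\end{equation*}
have the finite intersection property. If $\bigcap_{k=1}^n\Lambda(y_k,\eta)$ were empty, we could separate $(\eta,\dots,\eta)$ from the open convex set
\begin{equation*}
 \bigl\{a\in\R^n:\text{there is an $\ell\in\Lambda$ with $a_k>\Phi(\ell,y_k)$ for all $k$}\bigr\}.
\end{equation*}
This would give $\lambda_k\ge0$ with sum one such that $\sum_k\lambda_k\Phi(\ell,y_k)\ge\eta$ for all $\ell\in\Lambda$, contradicting \eqref{eq:average} for the vectors $\lambda_k^{1/2}y_k$. If the vectors $\pi y_k$ span $Y/Z$, then $\bigcap_{k=1}^n\Lambda(y_k,1)$ is bounded in the reflexive space $\mc L(Y/Z,Y)$ and hence weakly compact. So there is an $\ell$ which lies in all the sets $\Lambda(y,\eta)$, and $Q:=I-\ell\pi$ is as required.
\end{proof}

The second lemma is well known. It will allow us to restrict to operators with values in a Hilbert space.

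\begin{lemma}\label{lemma:type}
Let $Y$ be a Banach space of type $2$. For all $y_1,\dots,y_n\in Y$ there is a contraction $U\colon Y\to\ell^2_n$ with
\begin{equation*}
 \E\nrms{\sum_{k=1}^n\eps_ky_k}^2\lesssim_Y\sum_{k=1}^n\nrm{Uy_k}^2.
\end{equation*}
\end{lemma}

\begin{proof}
Let $(\gamma_k)_{k\ge1}$ be independent standard complex Gaussians on $\Omega$ and let $\tau$ be the Gaussian type $2$ constant of $Y$. Take $g\in L^2(\Omega;Y^*)$ of norm one such that
\begin{equation*}
 \nrms{\sum_{k=1}^n\gamma_ky_k}_{L^2(\Omega;Y)}\le2\,\Bigl|\sum_{k=1}^n\ip{y_k,\E\,\gamma_kg}\Bigr|
\end{equation*}
and define $w\colon\ell^2_n\to Y^*$ by $we_k:=\E\,\gamma_kg$. Let $a_1,\dots,a_m\in\ell^2_n$ be the rows of a contractive matrix $(a_{lk})$. By the covariance domination inequality for Gaussian sums, we have for $u_1,\dots,u_m\in Y$
\begin{align*}
 \Bigl|\sum_{l}\ip{u_l,wa_l}\Bigr|&\le\nrms{\sum_k\gamma_k\sum_la_{lk}u_l}_{L^2(\Omega;Y)}\\
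 &\le\nrms{\sum_l\gamma_lu_l}_{L^2(\Omega;Y)}\le\tau\Bigl(\sum_l\nrm{u_l}^2\Bigr)^{1/2}.
\end{align*}
So the $2$-summing norm of $w$ is at most $\tau$. By Pietsch's domination theorem (see \cite[Chapter 2]{DJT95}) we can write $w=VD$, where $D\colon\ell^2_n\to\ell^2_n$ has Hilbert--Schmidt norm at most one and $V\colon\ell^2_n\to Y^*$ has norm at most $\tau$. With $U:=\tau^{-1}V^*|_Y$ we obtain
\begin{equation*}
 \Bigl|\sum_k\ip{y_k,we_k}\Bigr|=\tau\Bigl|\sum_k\ip{Uy_k,De_k}\Bigr|\le\tau\Bigl(\sum_k\nrm{Uy_k}^2\Bigr)^{1/2}.
\end{equation*}
The lemma follows, since Gaussian sums dominate Rademacher sums up to an absolute constant.
\end{proof}

\section{The \texorpdfstring{$\mc R$}{R}-boundedness of thin families}\label{section:thin}
We will now combine the almost orthogonal projections of Lemma \ref{lemma:splitting} with thinness. Thinness enters only through the next lemma.

\begin{lemma}\label{lemma:orthogonal}
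Let $X$ be a Banach space, let $\mc H$ be a Hilbert space and let $\Gamma\subseteq\mc L(X,\mc H)$ be thin with constants $C,q$. There is an $r>0$, depending only on $C$ and $q$, with the following property. For all $d\ge2$ and every subspace $F\subseteq X$ of dimension at most $d$ there is a closed subspace $Z\subseteq X$ of codimension at most $d^r$ such that
\begin{equation*}
 \abs{(Tz|Tf)}\le d^{-1}\nrm{z}\nrm{f},\qquad T\in\Gamma,\ z\in Z,\ f\in F.
\end{equation*}
\end{lemma}

\begin{proof}
Set $\delta:=d^{-2}/(2C+1)$ and let $f\in X$ be a unit vector. Cover $\{Tf:T\in\Gamma\}$ by at most $C\delta^{-q}$ balls of radius $\delta$, whose centres we may assume to have norm at most $C+1$. For each centre $h$, cover the set of functionals $\{(T\cdot|h):T\in\Gamma\}$ by at most $C\delta^{-q}$ balls in $X^*$ of radius $(C+1)\delta$. If $z$ is annihilated by the centres of all these balls in $X^*$, then
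\begin{equation*}
 \abs{(Tz|Tf)}\le(2C+1)\delta\nrm{z}=d^{-2}\nrm{z},\qquad T\in\Gamma.
\end{equation*}
Do this for each vector $f$ of an Auerbach basis of $F$ and let $Z$ be the common kernel of the resulting functionals. Then $Z$ satisfies the required estimate and its codimension is at most $C^2(2C+1)^{2q}d^{4q+1}$.
\end{proof}

In the following criterion we start the indices at $2$ to match the construction in Section \ref{section:space}.

\begin{theorem}\label{theorem:thin}
Let $X$ be a reflexive Banach space. For $i\ge2$ let $d_i\ge2$ and $\theta_i\in(0,1)$ satisfy
\begin{equation}\label{eq:growth}
 \lim_{i\to\infty}\frac{\log d_{i+1}}{\log d_i}=\infty,\qquad\sum_{i=2}^\infty\theta_i\log d_i<\infty.
\end{equation}
Suppose that there are equivalent norms $\nrm{\cdot}_{(2)}\ge\nrm{\cdot}_{(3)}\ge\cdots$ on $X$, closed subspaces $X_2\supseteq X_3\supseteq\cdots$ with trivial intersection and a constant $K$ such that for all $i\ge2$
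\begin{enumerate}[(i)]
 \item\label{it:defect} $(X,\nrm{\cdot}_{(i)})$ has defect $\theta_i$.
 \item\label{it:codim} $X_i$ has codimension at most $d_i$ and $\nrm{x}_X\le K\nrm{x}_{(i+2)}$ for all $x\in X_i$.
\end{enumerate}
Let $Y$ be a Banach space of type $2$ and let $\Gamma\subseteq\mc L(X,Y)$ be thin with constants $C,q$. Then $\Gamma$ is $\mc R$-bounded, with a bound that depends on $\Gamma$ only through $C$ and $q$.
\end{theorem}

\begin{proof}
In this proof implicit constants may depend on the data in the statement, but on $\Gamma$ only through $C$ and $q$. If $U\colon Y\to\ell^2_n$ is a contraction, then $\{UT:T\in\Gamma\}$ is thin with the same constants. By Lemma \ref{lemma:type} we may therefore assume that $Y$ is a Hilbert space. The constants below do not depend on this Hilbert space.

We first construct a decomposition of $X$ adapted to $\Gamma$. Let $r$ be as in Lemma \ref{lemma:orthogonal} and use \eqref{eq:growth} to fix $i_0\ge2$ such that $2d_i+d_i^r\le d_{i+1}$ for all $i\ge i_0$. Put $G_{i_0}:=X$. Let $i\ge i_0$ and suppose that
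\begin{equation*}
 X=F_{i_0+1}\oplus\dots\oplus F_i\oplus G_i,
\end{equation*}
where $G_i$ is closed and has codimension at most $d_i$. Let $Z_i$ be the subspace given by Lemma \ref{lemma:orthogonal} for $F=F_{i_0+1}\oplus\dots\oplus F_i$ and $d=d_i$. Then
\begin{equation*}
 G_{i+1}:=G_i\cap X_i\cap Z_i
\end{equation*}
has codimension at most $d_{i+1}$ in $X$. Let $Q_{i+1}\colon G_i\to G_{i+1}$ be the projection given by Lemma \ref{lemma:splitting}\ref{it:pythagoras} for the space $(G_i,\nrm{\cdot}_{(i+1)})$ and let $F_{i+1}$ be its kernel. This completes the inductive step.

For $x\in X$ set $g_{i_0}:=x$ and define
\begin{equation*}
 g_i:=Q_ig_{i-1}\in G_i,\qquad D_ix:=g_{i-1}-g_i\in F_i,\qquad i>i_0.
\end{equation*}
The maps $D_i$ are linear. Since the norms decrease, we have
\begin{equation*}
 \nrm{D_ix}_{(i)}^2+\nrm{g_i}_{(i)}^2\le(3d_i)^{2\theta_i}\nrm{g_{i-1}}_{(i)}^2\le(3d_i)^{2\theta_i}\nrm{g_{i-1}}_{(i-1)}^2.
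\end{equation*}
The product of the numbers $(3d_i)^{2\theta_i}$ converges by \eqref{eq:growth}, so iterating gives
\begin{equation}\label{eq:lower}
 \sum_{i>i_0}\nrm{D_ix}_{(i)}^2+\sup_{i>i_0}\,\nrm{g_i}_{(i)}^2\lesssim\nrm{x}_X^2.
\end{equation}
As $g_i\in X_{i-1}$, assumption \ref{it:codim} shows that $(g_i)_{i>i_0}$ is bounded in $X$. All its weak cluster points lie in $\bigcap_iX_i=\{0\}$. Hence $g_i\to0$ weakly, that is, $x=\sum_{i>i_0}D_ix$ with weak convergence. Moreover we have
\begin{equation}\label{eq:compare}
 \nrm{D_ix}_X\lesssim\nrm{D_ix}_{(i)},\qquad i>i_0.
\end{equation}
For $i\ge i_0+2$ this follows from \ref{it:codim} and $F_i\subseteq G_{i-1}\subseteq X_{i-2}$, and for $i=i_0+1$ it follows from the equivalence of the norms.

Now take $T\in\Gamma$. If $i_0<i\le j-2$, then $D_jx\in G_{j-1}\subseteq Z_{j-2}$ and thus
\begin{equation*}
 \abs{(TD_jx|TD_ix)}\le d_{j-2}^{-1}\nrm{D_jx}_X\nrm{D_ix}_X.
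\end{equation*}
For $\abs{i-j}\le1$ the same holds with $C^2$ in place of $d_{j-2}^{-1}$. Note that $\sum_jj/d_j<\infty$ by \eqref{eq:growth}. Expanding the square and using \eqref{eq:compare}, we obtain
\begin{equation}\label{eq:upper}
 \nrm{Tx}_Y^2\le\liminf_{n\to\infty}\,\nrms{\sum_{i=i_0+1}^nTD_ix}_Y^2\lesssim\sum_{i>i_0}\nrm{D_ix}_{(i)}^2.
\end{equation}

Finally let $T_1,\dots,T_n\in\Gamma$ and $x_1,\dots,x_n\in X$. Since $\dim F_i\le d_i$, we can use \eqref{eq:upper}, Lemma \ref{lemma:splitting}\ref{it:cotype} and \eqref{eq:lower} in turn to get
\begin{align*}
 \E\nrms{\sum_{k=1}^n\eps_kT_kx_k}_Y^2&=\sum_{k=1}^n\nrm{T_kx_k}_Y^2\lesssim\sum_{i>i_0}\sum_{k=1}^n\nrm{D_ix_k}_{(i)}^2\\
 &\le\sum_{i>i_0}d_i^{2\theta_i}\,\E\nrms{D_i\sum_{k=1}^n\eps_kx_k}_{(i)}^2\lesssim\E\nrms{\sum_{k=1}^n\eps_kx_k}_X^2.\qedhere
\end{align*}
\end{proof}

\begin{remark}\label{remark:hereditary}
The assumptions of Theorem \ref{theorem:thin} pass to every closed subspace $X'$ of $X$, by restricting the norms and replacing $X_i$ by $X'\cap X_i$.
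\end{remark}

\section{A construction by complex interpolation}\label{section:space}
In this section we build a non-Hilbertian space which satisfies the assumptions of Theorem \ref{theorem:thin}. For $i\ge2$ set
\begin{equation*}
 d_i:=2^{2^{i^2}},\qquad\theta_i:=2^{-i^2-i},\qquad N_i:=d_{i+1}^{1/8}=2^{2^{i^2+2i-2}}.
\end{equation*}
Then \eqref{eq:growth} holds, and $N_i^{\theta_i}=2^{2^{i-2}}$ gives
\begin{equation}\label{eq:summable}
 \sum_{i=2}^\infty N_i^{-2\theta_i}<\infty.
\end{equation}
For $m\ge1$ let $I_m:=\{2^m,\dots,2^{m+1}-1\}$ and $K_m:=d_{2^{m+1}}$. For $i\in I_m$ we have $\log K_m\le2^{4i^2}$, and
\begin{equation}\label{eq:K}
 K_m\ge N_i^8,\qquad\log K_m\le\tfrac14N_i,\qquad(\log K_m)^{\theta_i}\le2.
\end{equation}

For $j\ge2$ let $E_j:=\CC^{N_j^7}$ with the Euclidean norm. Let $H:=\bigoplus_{j\ge2}E_j$ be the Hilbert space sum, with norm $\abs{\cdot}$. For $j\in I_m$ we fix unit vectors $v_{j,s}\in E_j$, $1\le s\le K_m$, with
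\begin{equation}\label{eq:v}
 \abs{(v_{j,s}|v_{j,s'})}\le N_j^{-3},\qquad s\ne s'.
\end{equation}
To see that they exist, choose their coordinates independently and uniformly from $\{\pm N_j^{-7/2}\}$. By Hoeffding's inequality a given pair violates \eqref{eq:v} with probability at most $2\ee^{-N_j/2}$, and by \eqref{eq:K} there are fewer than $\frac12\ee^{N_j/2}$ pairs. Next define
\begin{equation*}
 b_{i,s}:=\sum_{j\in I_m,\,j\ge i}\frac{v_{j,s}}{j-i+2},\qquad i\in I_m,\ 1\le s\le K_m.
\end{equation*}
Since $\sum_{l\ge2}l^{-2}<1$, these vectors satisfy
\begin{equation}\label{eq:b}
 \tfrac14\le\abs{b_{i,s}}^2\le1,\qquad\abs{(b_{i,s}|b_{i,s'})}\le N_i^{-3},\qquad s\ne s'.
\end{equation}
For $i\in I_m$ let $V_i$ be the space $H$ with the equivalent norm
\begin{equation*}
 \nrm{x}_{V_i}:=\max\Bigl\{N_i^{-1}\abs{x},\ \max_{1\le s\le K_m}\abs{(x|b_{i,s})}\Bigr\}
\end{equation*}
and let $W_i:=[H,V_i]_{\theta_i}$. The functional $(\cdot|b_{i,s})$ is contractive on both $H$ and $V_i$, so
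\begin{equation}\label{eq:W}
 \abs{(x|b_{i,s})}\le\nrm{x}_{W_i}\le\abs{x}^{1-\theta_i}\nrm{x}_{V_i}^{\theta_i}\le\abs{x},\qquad x\in H.
\end{equation}
We now define
\begin{equation}\label{eq:X}
 \begin{aligned}
 \nrm{x}_{(k)}&:=\Bigl(\abs{x}^2+\sum_{i\ge k}\nrm{x}_{W_i}^2\Bigr)^{1/2},\qquad k\ge2,\\
 X&:=\bigl\{x\in H:\nrm{x}_X:=\nrm{x}_{(2)}<\infty\bigr\}.
 \end{aligned}
\end{equation}
By \eqref{eq:W} all the norms $\nrm{\cdot}_{(k)}$ are equivalent on $X$, and by \eqref{eq:W} and \eqref{eq:summable} each $E_j$ is contained in $X$. The space $(X,\nrm{\cdot}_{(k)})$ is the diagonal in the $\ell^2$-sum of $H,W_k,W_{k+1},\dots$, which is a closed subspace. In particular, $X$ is a Banach space. Finally, let $X_k$ be the space of all $x\in X$ which are orthogonal to $E_j$ for all $j<k$.

The triangular matrix $(\frac1{j-i+2})_{j\ge i}$ is unbounded on $\ell^2$, which will prevent $X$ from being Hilbertian. However, its corners $i<k\le j$ have norm at most $\pi$ by Hilbert's inequality. This yields the following estimate.

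\begin{lemma}\label{lemma:corner}
For $k\ge2$ and $x\in X_k$ we have $\sum_{2\le i<k}\nrm{x}_{W_i}^2\lesssim\abs{x}^2$.
\end{lemma}

\begin{proof}
Suppose that $(u_s)_{s\in S}$ are vectors in the unit ball of $H$ with $\abs{(u_s|u_{s'})}\le\mu$ for $s\ne s'$, and that $\#S\le1/\mu$. Then their Gram matrix has norm at most $2$, so
\begin{equation}\label{eq:gram}
 \sum_{s\in S}\abs{(h|u_s)}^2\le2\abs{h}^2,\qquad\Bigl|\sum_{s\in S}c_su_s\Bigr|^2\le2\sum_{s\in S}\abs{c_s}^2
\end{equation}
for all $h\in H$ and scalars $c_s$.

Assume that $\abs{x}=1$, fix $i<k$ and set
\begin{equation*}
 S_i:=\bigl\{s:\abs{(x|b_{i,s})}>N_i^{-1}\bigr\},\qquad x':=\sum_{s\in S_i}\frac{(x|b_{i,s})}{\abs{b_{i,s}}^2}\,b_{i,s}.
\end{equation*}
We have $\#S_i<2N_i^2$. Indeed, by \eqref{eq:b} a subset of $S_i$ with exactly $2N_i^2\le N_i^3$ elements would violate \eqref{eq:gram}. Using \eqref{eq:b} and \eqref{eq:gram} again, we find
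\begin{equation*}
 \abs{x'}^2\le32\sum_{s\in S_i}\abs{(x|b_{i,s})}^2\le64,
\end{equation*}
and for every $s$, whether in $S_i$ or not,
\begin{equation*}
 \abs{(x-x'|b_{i,s})}\le N_i^{-1}+4N_i^{-3}\,\#S_i\le9N_i^{-1}.
\end{equation*}
Thus $\abs{x-x'}\le9$ and $\nrm{x-x'}_{V_i}\le9N_i^{-1}$. Applying \eqref{eq:W} to $x-x'$ and to $x'$, we conclude that
\begin{equation}\label{eq:layer}
 \nrm{x}_{W_i}^2\lesssim N_i^{-2\theta_i}+\sum_{s\in S_i}\abs{(x|b_{i,s})}^2.
\end{equation}

Let $m$ be such that $k\in I_m$. If $i<2^m$, then $x$ is orthogonal to all $b_{i,s}$, so $S_i$ is empty. The union $S$ of the sets $S_i$ with $2^m\le i<k$ has at most $2kN_k^2\le N_k^3$ elements. Let $x_j$ be the component of $x$ in $E_j$. By Hilbert's inequality, \eqref{eq:v} and \eqref{eq:gram} we get
\begin{align*}
 \sum_{i<k}\sum_{s\in S_i}\abs{(x|b_{i,s})}^2&\le\sum_{s\in S}\ \sum_{2^m\le i<k}\Bigl|\sum_{j\in I_m,\,j\ge k}\frac{(x_j|v_{j,s})}{j-i+2}\Bigr|^2\\
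 &\le\pi^2\sum_{j\in I_m,\,j\ge k}\ \sum_{s\in S}\abs{(x_j|v_{j,s})}^2\le2\pi^2.
\end{align*}
Summing \eqref{eq:layer} over $i<k$ and using \eqref{eq:summable} completes the proof.
\end{proof}

\begin{theorem}\label{theorem:space}
The space $X$ in \eqref{eq:X} has the following properties:
\begin{enumerate}[(i)]
 \item\label{it:UMD} $X$ is a UMD space of type $2$.
 \item\label{it:assumptions} $X$ satisfies the assumptions of Theorem \ref{theorem:thin}.
 \item\label{it:basis} The standard unit vectors of $E_2,E_3,\dots$, in this order, form a Schauder basis of $X$.
 \item\label{it:notHilbert} $X$ does not have cotype $2$, so it is not isomorphic to a Hilbert space.
\end{enumerate}
\end{theorem}

\begin{proof}
For \ref{it:UMD} let $i\in I_m$ and $r:=\log K_m$. The space $V_i$ embeds isometrically into $H\oplus_\infty\ell^\infty_{K_m}$, and $\ell^\infty_{K_m}$ is $\ee$-isomorphic to $\ell^r_{K_m}$. The UMD constant and the type $2$ constant of $\ell^r$ are at most an absolute multiple of $r$ for $r\ge2$ (see \cite[Chapter 4]{HNVW16} and \cite[Chapter 7]{HNVW17}). For $H$ both constants equal one. By \eqref{eq:bochner} and \eqref{eq:K}, both constants of $W_i$ are therefore
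$\lesssim(\log K_m)^{\theta_i}\le2.$
These bounds pass to the $\ell^2$-sum of $H,W_2,W_3,\dots$ and to its subspace $X$. In particular, $X$ is superreflexive.

For \ref{it:assumptions} note that $H$ and the spaces $W_i$ with $i\ge k$ have defect $\theta_k$, so $(X,\nrm{\cdot}_{(k)})$ has defect $\theta_k$ as well. The closed subspaces $X_k$ decrease and have trivial intersection. We have $X_2=X$, and for $k\ge3$ the codimension of $X_k$ is
\begin{equation*}
 \sum_{2\le j<k}N_j^7\le N_{k-1}^8=d_k.
\end{equation*}
By Lemma \ref{lemma:corner} and \eqref{eq:W} we also have
\begin{equation}\label{eq:onXk}
 \nrm{x}_X^2\le\nrm{x}_{(k+2)}^2+2\abs{x}^2+\sum_{2\le i<k}\nrm{x}_{W_i}^2\lesssim\nrm{x}_{(k+2)}^2,\qquad x\in X_k.
\end{equation}

For \ref{it:basis} let $P_n$ be the orthogonal projection in $H$ which deletes the first $n-1$ coordinates, and suppose that the $n$-th unit vector lies in $E_k$. For $i>k$ we have $P_nb_{i,s}=b_{i,s}$. Thus $P_n$ is a contraction on $H$ and on $V_i$, and hence on $W_i$. Since $P_n$ maps $X$ into $X_k$, it follows from \eqref{eq:onXk} that
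\begin{equation*}
 \nrm{P_nx}_X\lesssim\nrm{P_nx}_{(k+2)}\le\nrm{x}_{(k+2)}\le\nrm{x}_X,\qquad x\in X.
\end{equation*}
So the unit vectors form a basic sequence. As $X$ is reflexive and $P_nx\to0$ in $H$, we also have $P_nx\to0$ weakly in $X$. The span of the unit vectors is therefore weakly dense, and hence dense, in $X$.

For \ref{it:notHilbert} fix $m\ge1$, write $L:=2^m$ and define
\begin{equation*}
 u_s:=\sum_{j\in I_m}v_{j,s},\qquad g:=K_m^{-1/2}\sum_{s=1}^{K_m}\eps_su_s.
\end{equation*}
For the $L/2$ smallest $i\in I_m$ we have $(u_s|b_{i,s})\ge\sum_{l=2}^{L/2+2}l^{-1}\gtrsim m$. So \eqref{eq:W} gives
\begin{equation}\label{eq:large}
 \nrm{u_s}_X^2\gtrsim m^2L,\qquad1\le s\le K_m.
\end{equation}
On the other hand $\E\abs{g}^2=L$. For $i\in I_m$ we have $\abs{(u_s|b_{i,s})}^2\le L$, and by \eqref{eq:v} we have $\abs{(u_{s'}|b_{i,s})}^2\le LN_i^{-6}$ for $s'\ne s$. Hence, by \eqref{eq:K},
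\begin{equation*}
 \E\abs{(g|b_{i,s})}^2\le L\,(K_m^{-1}+N_i^{-6})\le2LN_i^{-6}.
\end{equation*}
Scalar Rademacher sums are subgaussian, so
\begin{equation*}
 \E\max_{1\le s\le K_m}\abs{(g|b_{i,s})}^2\lesssim LN_i^{-6}\log K_m\le LN_i^{-2}.
\end{equation*}
For $i\notin I_m$ the vector $g$ is orthogonal to all $b_{i,s}$. Thus $\E\nrm{g}_{V_i}^2\lesssim LN_i^{-2}$ for all $i\ge2$. By \eqref{eq:W}, H\"older's inequality and \eqref{eq:summable} we obtain
\begin{equation*}
 \E\nrm{g}_X^2\le L+\sum_{i\ge2}L^{1-\theta_i}\bigl(\E\nrm{g}_{V_i}^2\bigr)^{\theta_i}\lesssim L.
\end{equation*}
Comparing this with \eqref{eq:large}, we see that the cotype $2$ constant of the subspace $\bigoplus_{j\in I_m}E_j$ of $X$ is $\gtrsim m$. As $m$ was arbitrary, the proof is complete.
\end{proof}

\begin{remark}
The space $X$ is a weak Hilbert space in the sense of Pisier \cite{Pi88}. Indeed, let $F\subseteq X$ satisfy $d_{k+1}<\dim F\le d_{k+2}$ for some $k\ge2$. Then $F\cap X_k$ has at least half the dimension of $F$, and its cotype $2$ constant is uniformly bounded by \eqref{eq:onXk} and Lemma \ref{lemma:splitting}\ref{it:cotype}. Since $X$ has type $2$, the theorems of Kwapie\'n and Maurey show that these subspaces are uniformly Euclidean and uniformly complemented.

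On the other hand, $\bigoplus_{j\in I_m}E_j$ has dimension at most $K_m$, and its Banach--Mazur distance to a Euclidean space is $\gtrsim m\eqsim\log\log\log K_m$. In a weak Hilbert space with an unconditional basis, the Euclidean distances of $n$-dimensional subspaces grow more slowly than any iterated logarithm of $n$ (see \cite{NT92} and the discussion in \cite{JS12}). So that result does not extend to weak Hilbert spaces with a Schauder basis.
\end{remark}

\section{Applications}\label{section:applications}
To apply Theorem \ref{theorem:thin} to sectorial operators, we need to know that their resolvents are thin. The reason is that resolvents at well-separated points on a ray multiply almost like the partial sum projections of a Schauder basis. We can therefore use the doubling argument from \cite{GG71,Ja72}.

\begin{proposition}\label{proposition:resolvent}
Let $A$ be a sectorial operator on a superreflexive Banach space $Y$ and let $\omega(A)<\sigma<\pi$. Then $\{zR(z,A):z\in\CC\setminus\overline{\Sigma}_\sigma\}$ is thin.
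\end{proposition}

\begin{proof}
We estimate the covering numbers of the orbits in $Y$. The argument only uses the norm estimates \eqref{eq:lipschitz} and \eqref{eq:product} below, boundedness and commutativity, so it applies equally to the adjoints on the superreflexive space $Y^*$. After renorming we may assume that $Y^*$ is uniformly convex. Let $M\ge1$ be a bound for the family. For $\sigma<\operatorname{Im}\zeta<2\pi-\sigma$ we have
\begin{equation}\label{eq:lipschitz}
 \nrms{\frac{\mathrm d}{\mathrm d\zeta}\,\ee^\zeta R(\ee^\zeta,A)}\le M+M^2\le2M^2.
\end{equation}
Up to an error $\delta$ in operator norm, the family is thus covered by its restrictions to $\lesssim_M\delta^{-1}$ rays. So it suffices to treat one ray, with constants independent of that ray.

Fix $\varphi\in(\sigma,2\pi-\sigma)$ and write $T(t):=t\ee^{i\varphi}R(t\ee^{i\varphi},A)$ for $t>0$. The resolvent identity reads $(t-s)T(s)T(t)=tT(s)-sT(t)$, so
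\begin{equation}\label{eq:product}
 \nrm{T(s)T(t)-T(s)}\le4M\,\frac st,\qquad t\ge2s>0.
\end{equation}
Let $\nrm{y}\le1$ and $\delta\in(0,1)$. Suppose that $0<t_0<t_1<\dots<t_N$ satisfy
\begin{equation*}
 \nrm{T(t_k)y-T(t_{k-1})y}\ge\delta,\qquad1\le k\le N.
\end{equation*}
We will show that $N\lesssim_{Y,M}\delta^{-q}$ for some $q$ depending only on $Y$ and $M$. This bounds the size of every $\delta$-separated subset of $\{T(t)y:t>0\}$, and hence its covering number.

We may assume $N\ge3$. Let $n$ be the largest power of two with $3n^2\le N$, so that $N<12n^2$. Set $c:=(2M^2)^{-1}$ and $\eta:=8M\ee^{-c(n-1)\delta}$. If $n\ge\delta^{-2}$ and $n$ exceeds a constant depending only on $M$, then $n\eta\le\frac12$. Otherwise there is nothing to prove, so we assume that $n\eta\le\frac12$. Define
\begin{equation*}
 \Delta_j:=T(t_{2jn})-T(t_{2jn-1}),\qquad P_j:=T(t_{(2j+1)n}),\qquad1\le j\le n.
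\end{equation*}
By \eqref{eq:lipschitz} we have $t_k/t_{k-1}\ge\ee^{c\delta}$ for all $k$. Therefore \eqref{eq:product} gives
\begin{equation}\label{eq:chain}
 \nrm{\Delta_jP_k-\Delta_j}\le\eta\quad\text{if }j\le k,\qquad\nrm{\Delta_jP_k}\le\eta\quad\text{if }j>k.
\end{equation}
Choose unit vectors $y_j^*\in Y^*$ with $\ip{\Delta_jy,y_j^*}\ge\delta$ and put $w_j:=\Delta_j^*y_j^*$.

By uniform convexity there is a $\lambda\in[\frac32,2)$ such that $\nrm{u+v}\le\lambda$ for all $u,v$ in the unit ball of $Y^*$ with $\nrm{u-v}\ge\frac1{4M}$. We claim that every sum of $2^l$ consecutive vectors $w_j$ has norm at most $B_l:=2M\lambda^l$. This is clear for $l=0$. Assume it holds for $l$, let $u$ and $v$ be two adjacent sums of length $2^l$ and let $k$ be the last index occurring in $u$. If $\nrm{u-v}\ge B_l/(4M)$, then $\nrm{u+v}\le\lambda B_l$. If not, then \eqref{eq:chain} yields
\begin{equation*}
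 \nrm{u}\le\nrm{P_k^*(u-v)}+n\eta\le\tfrac14B_l+\tfrac12\le\tfrac12B_l,
\end{equation*}
so $\nrm{u+v}\le\frac32B_l\le\lambda B_l$. This proves the claim. It follows that
\begin{equation*}
 n\delta\le\Bigl\langle y,\sum_{j=1}^nw_j\Bigr\rangle\le2Mn^{\log_2\lambda}.
\end{equation*}
Hence $n\le(2M/\delta)^{1/(1-\log_2\lambda)}$, which gives the required bound on $N$.
\end{proof}

We can now complete the proof of Theorem \ref{theorem:main}.

\begin{corollary}\label{corollary:sectorial}
Let $X$ be the space in \eqref{eq:X} and let $Y$ be a closed subspace of $X$.
\begin{enumerate}[(i)]
 \item\label{it:Rsect} Every sectorial operator $A$ on $Y$ is $\mc R$-sectorial with $\omega_{\mc R}(A)=\omega(A)$.
 \item\label{it:MR} If $-A$ generates a bounded analytic $C_0$-semigroup on $Y$, then $A$ has maximal $L^p$-regularity for all $p\in(1,\infty)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{theorem:space} and Remark \ref{remark:hereditary}, $Y$ is a UMD space of type $2$ which satisfies the assumptions of Theorem \ref{theorem:thin}. For $\omega(A)<\sigma<\pi$ the family \eqref{eq:resolvents} is thin by Proposition \ref{proposition:resolvent}, and thus $\mc R$-bounded by Theorem \ref{theorem:thin}. This proves \ref{it:Rsect}. In the situation of \ref{it:MR} we get $\omega_{\mc R}(A)=\omega(A)<\frac\pi2$, so the theorem of Weis quoted in the introduction applies.
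\end{proof}

\begin{remark}~
\begin{enumerate}[(i)]
 \item On UMD spaces $\mc R$-boundedness is preserved by taking adjoints (see \cite[Chapter 8]{HNVW17}). So $X^*$ is a second non-Hilbertian UMD space with a Schauder basis and the maximal regularity property, this time of cotype $2$.
 \item By the theorem of Kalton and Lancien, every closed subspace of $X$ with an unconditional basis is isomorphic to a Hilbert space. In particular, the basis in Theorem \ref{theorem:space}\ref{it:basis} is necessarily conditional.
\end{enumerate}
\end{remark}

Our second application concerns the $H^\infty$-calculus, for which we refer to \cite{Ha06} and \cite[Chapter 10]{HNVW17}. We write $\omega_{H^\infty}(A)$ for the infimum of all $\sigma$ such that $A$ has a bounded $H^\infty(\Sigma_\sigma)$-calculus. On a Hilbert space the boundedness of this calculus is equivalent to quadratic estimates, and thereby to a description of the fractional domains by the real interpolation method (see \cite{AMN97}). The same turns out to be true on $X$.

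\begin{proposition}\label{proposition:real}
Let $A$ be an invertible sectorial operator on the space $X$ in \eqref{eq:X} and let $\theta\in(0,1)$. Then $A$ has a bounded $H^\infty$-calculus if and only if $D(A^\theta)=(X,D(A))_{\theta,2}$ with equivalent norms. In this case $\omega_{H^\infty}(A)=\omega(A)$ and
\begin{equation*}
 [X,D(A)]_\theta=(X,D(A))_{\theta,2}.
\end{equation*}
\end{proposition}

\begin{proof}
Note that $A$ is densely defined, as $X$ is reflexive. By Dore's theorem \cite{Do99} the part of $A$ in $(X,D(A))_{\theta,2}$ has a bounded $H^\infty$-calculus. Since $A$ is similar to its part in $D(A^\theta)$, the ``if'' statement follows.

Conversely, suppose that $A$ has a bounded $H^\infty$-calculus. Implicit constants may now depend on $A$ and $\theta$. Set $\psi(z):=z^{1-\theta}(1+z)^{-1}$ and $\phi(z):=z^{(1-\theta)/2}(1+z)^{-1/2}$, so that $\psi=\phi^2$. For all $t>0$, $n\ge1$ and all choices of signs we have
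\begin{equation}\label{eq:unconditional}
 \nrms{\sum_{\abs{k}\le n}\pm\phi(2^ktA)}+\nrms{\sum_{\abs{k}\le n}\pm\psi(2^ktA)}\lesssim1.
\end{equation}
Fix $y\in X$ and $t>0$. Choose unit vectors $x_k^*\in X^*$ which norm $\psi(2^ktA)y$ and define $T_k\colon X\to\ell^2(\Z)$ by
\begin{equation*}
 T_kx:=\ip{\phi(2^ktA)x,x_k^*}\,e_k,\qquad k\in\Z.
\end{equation*}
The UMD space $X$ has cotype $q$ for some $q\in[2,\infty)$, so \eqref{eq:unconditional} gives $\sum_k\nrm{T_kx}^q\lesssim\nrm{x}^q$. We also have $\sum_k\nrm{T_k^*h}^2\lesssim\nrm{h}^2$. Thus all but $\lesssim\delta^{-q}$ elements of the orbit of a unit vector have norm at most $\delta$. So $\{T_k:k\in\Z\}$ is thin, with constants independent of $y$ and $t$. By Theorem \ref{theorem:thin} and \eqref{eq:unconditional} we get
\begin{align*}
 \sum_{\abs{k}\le n}\nrm{\psi(2^ktA)y}^2&=\sum_{\abs{k}\le n}\nrm{T_k\phi(2^ktA)y}^2\\
 &\lesssim\E\nrms{\sum_{\abs{k}\le n}\eps_k\phi(2^ktA)y}^2\lesssim\nrm{y}^2.
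\end{align*}
The same estimate holds for the adjoints $\psi(2^ktA)^*$, by \eqref{eq:unconditional} and because $X^*$ has cotype $2$. Letting $n\to\infty$ and integrating over $t\in[1,2]$, we obtain
\begin{equation*}
 \int_0^\infty\nrm{\psi(tA)y}^2\,\frac{\mathrm dt}t\lesssim\nrm{y}^2,\qquad\int_0^\infty\nrm{\psi(tA)^*y^*}^2\,\frac{\mathrm dt}t\lesssim\nrm{y^*}^2
\end{equation*}
for $y\in X$ and $y^*\in X^*$. For $y\in D(A)$ we have the reproducing formula $\int_0^\infty\psi(tA)^2y\,\frac{\mathrm dt}t=cy$ with $c=\int_0^\infty\psi(t)^2\frac{\mathrm dt}t>0$ (see \cite[Section 5.2]{Ha06}). By the Cauchy--Schwarz inequality, the second estimate therefore implies the converse of the first for such $y$. Taking $y=A^\theta x$ and replacing $t$ by $1/t$, we arrive at
\begin{equation*}
 \nrm{A^\theta x}\eqsim\Bigl(\int_0^\infty\nrm{t^\theta A(t+A)^{-1}x}^2\,\frac{\mathrm dt}t\Bigr)^{1/2},\qquad x\in D(A^2).
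\end{equation*}
The right-hand side is an equivalent norm on $(X,D(A))_{\theta,2}$ (see \cite[Section 1.14]{Tr78}), and $D(A^2)$ is dense in both spaces. Hence $D(A^\theta)=(X,D(A))_{\theta,2}$.

Finally, $A$ has bounded imaginary powers, so $D(A^\theta)=[X,D(A)]_\theta$ by \cite[Theorem 1.15.3]{Tr78}. On a UMD space an operator with a bounded $H^\infty$-calculus satisfies $\omega_{H^\infty}(A)=\omega_{\mc R}(A)$ by \cite[Theorem 5.3]{KW01}, and this angle equals $\omega(A)$ by Corollary \ref{corollary:sectorial}.
\end{proof}

\end{document}
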